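\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem*{definition}{Definition}

\newcommand{\vep}{\varepsilon}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Laff}{L^2_{\mathrm{aff}}}

\begin{document}
\title[Mildly mixing directions of Abelian differentials]{Existence and
Hausdorff dimension of mildly mixing directions of Abelian differentials}
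\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an Abelian differential has a mildly mixing direction flow
if and only if no nonzero real linear combination of its real and
imaginary parts has integer periods. In this case the mildly mixing
directions have Hausdorff dimension one in every arc. It follows that for
$g\geq 2$ mildly mixing vertical flows have full Hausdorff dimension in
every open subset of every stratum. The same holds for interval exchange
transformations with any irreducible permutation that is not a rotation.
\end{abstract}
\maketitle

\section{Direction flows and rigid functions}
Let $(M,\omega)$ be an Abelian differential of genus $g\geq 2$, that is,
a nonzero holomorphic $1$-form $\omega$ on a compact Riemann surface $M$.
Prescribing the orders of the $\kappa$ zeros of $\omega$ singles out a
stratum $\cH$ of the moduli space. It is an orbifold of real dimension
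$2(2g+\kappa-1)$, and we write $\cH^1$ for its unit area part. Away from
the zeros, the primitives of $\omega$ are flat coordinates. Motion with
constant velocity $\theta\in\C\setminus\{0\}$ in these coordinates defines
almost everywhere a flow $\cF^{\omega,\theta}$ preserving the area $\mu$.
The values $\theta\in S^1$ give the direction flows, and $\theta=i$ gives
the vertical flow.

An $L^2$ function $f$ is {\em rigid} for a measure-preserving flow or
transformation $(T_t)$ if $f\circ T_{t_k}\to f$ in $L^2$ for some
$t_k\to+\infty$. The system is {\em mildly mixing} if all its rigid
functions are constant, or equivalently if it has no nontrivial rigid
factor (see \cite{Fu-We}). This property lies between weak and strong
mixing. There is an evident obstruction to it for direction flows. Put
\[\cT(\omega)=\R[\re\omega]+\R[\im\omega]\subset H^1(M,\R),\qquad
\Lambda(\omega)=\cT(\omega)\cap H^1(M,\Z).\]
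If $m=a[\re\omega]+b[\im\omega]\in\Lambda(\omega)$, then
$e_m=\exp\left(2\pi i\int (a\re\omega+b\im\omega)\right)$ is a well
defined function on $M$, and it is an eigenfunction of every direction
flow. Let $\Laff(\omega)$ be the closed linear span of these functions.
All its elements are rigid in all directions. It reduces to the constants
exactly when $\Lambda(\omega)=\{0\}$.

Direction flows are never strongly mixing \cite{Ka}, and weak mixing is by
now well understood. It holds for almost every vertical flow in a stratum
(Avila and Forni \cite{Av-Fo}) and in almost every direction on a
non-arithmetic Veech surface (Avila and Delecroix \cite{Av-De}).
Arana-Herrera, Chaika and Forni \cite{ACF} proved that it holds in almost
every direction whenever $\Lambda(\omega)=\{0\}$. Much less is known about
mild mixing. Almost every vertical flow in a stratum is rigid (see
\cite{Ve} and \cite[Section~1]{Fr}). Fr\k{a}czek \cite{Fr} showed that the
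mildly mixing ones are nevertheless dense. His examples have vertical
saddle connections, and they reduce to the special flows over rotations
studied in \cite{Fr-Le-Le}. Robertson \cite{Ro} proved that mildly mixing
interval exchange transformations have full Hausdorff dimension for the
permutations of type W. Non-rigidity of square-tiled interval exchanges
was studied by Ferenczi and Hubert \cite{Fe-Hu}.

We show that $\Lambda(\omega)$ is the only obstruction to mild mixing.
For {\em every} $(M,\omega)$, the directions whose rigid functions are
exactly the elements of $\Laff(\omega)$ have Hausdorff dimension one in
every arc (Theorem~\ref{main}). Thus a differential has a mildly mixing
direction if and only if $\Lambda(\omega)=\{0\}$, and then such directions
have dimension one in every arc (Corollary~\ref{equiv}). This applies in
particular to rational billiards (Corollary~\ref{billiards}). In each
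stratum it improves the density proved in \cite{Fr} to full Hausdorff
dimension in every open set (Corollary~\ref{strata}). We also remove the
type W hypothesis from Robertson's dimension theorem (Theorem~\ref{iet}).
Since rigidity is typical, full dimension cannot be replaced by positive
measure in these statements. We do not decide whether the mildly mixing
directions have positive measure on some special surfaces.

The proof has three components. In Section~\ref{secbessel} we attach a
function $e^\eta_m$ to every integer class $m$ and every point $\eta$ of
the Teichm\"uller disc of $\omega$, and we prove Bessel inequalities for
these functions. In Section~\ref{secrigid} we show that, along a bounded
Teichm\"uller ray, a rigid function must correlate with those $e^\eta_m$
for which $m$ is very close to $\cT(\omega)$. This is an analogue for
rigid functions of Veech's criterion for eigenfunctions \cite{Ve} (see
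\cite{Fo2} for a cohomological treatment of the latter). In
Section~\ref{secgrowth} we show that the distance from $m$ to
$\cT(\omega)$ grows on average. Here we use the theory of orbit closures
\cite{EM,EMM,Wr,Fi}, and we borrow from \cite{ACF} the reduction to the
Galois conjugates of the tangent bundle. In Section~\ref{secmain} these
facts are combined into one height function, in the manner of Margulis,
which controls all integer classes at once. Keeping it bounded produces
Cantor sets of directions. The bounded directions themselves were known to
have dimension one \cite{Kl-We,CCM}.

\section{The Hodge norm and orbit closures}\label{secprel}
Rescaling $\omega$ only changes the speed of its flows, so we assume that
$\mu(M)=1$. We write $\ex(x)=e^{2\pi ix}$.

\subsection{The action of $SL(2,\R)$}
The group $G=SL(2,\R)$ acts on $\C=\R^2$, and hence on differentials by
postcomposition. We use the operator norm on $G$, for which
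$\|B^{-1}\|=\|B\|$, and the matrices
\[g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
h_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
r_\varphi=\begin{pmatrix}\cos\varphi&\sin\varphi\\
-\sin\varphi&\cos\varphi\end{pmatrix}.\]
We regard all $\eta\in G\omega$ as structures on one topological surface
$M$. They share the zeros, the measure $\mu$ and the plane
$\cT=\cT(\omega)$, and $\cF^{B\omega,B\theta}=\cF^{\omega,\theta}$. For
$K\subset\cH^1$, the notation $\eta\in K$ refers to the class of $\eta$ in
the moduli space. Put
\[\cA_tF(\eta)=\frac1{2\pi}\int_0^{2\pi}F(g_tr_\varphi\eta)\,d\varphi.\]

\begin{definition}
A direction $\theta$ is {\em bounded} if $\{g_tB\omega:t\geq0\}$ is
relatively compact in $\cH^1$, where $B\in G$ takes $\theta$ to a positive
multiple of $i$. This does not depend on the choice of $B$.
\end{definition}

\subsection{Harmonic primitives}
Fix a point $o$ of the universal cover $\widetilde M$. For
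$v\in H^1(M,\R)$ let $P^\eta_v:\widetilde M\to\R$ be the primitive,
vanishing at $o$, of the harmonic representative of $v$ for the complex
structure of $\eta$. It is linear in $v$. The {\em Hodge norm} is given by
$\|v\|_\eta^2=\int_M|\nabla P^\eta_v|^2\,d\mu$. By the Dirichlet principle,
\begin{equation}\label{lip}
\|B\|^{-1}\|v\|_\eta\leq\|v\|_{B\eta}\leq\|B\|\,\|v\|_\eta .
\end{equation}
If $v=a[\re\eta]+b[\im\eta]$, then $\|v\|^2_\eta=a^2+b^2$ and
$P^\eta_v=a\re z+b\im z$, where $z(p)=\int_o^p\eta$. In particular, for
$v\in\cT$ the function $P_v^\eta$ is the same for all $\eta\in G\omega$.
Let $v\mapsto v^\perp$ be the projection along $\cT$ onto the symplectic
complement of $\cT$. It does not depend on $\eta\in G\omega$, and it is
orthogonal for the Hodge norm of each such $\eta$.

Let $K\subset\cH^1$ be compact. The following standard bounds hold
locally, and therefore uniformly for $\eta\in K$. The flat diameter is
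bounded, and all saddle connections are longer than some $\ell=\ell(K)>0$.
The surface is a union of boundedly many Euclidean triangles of bounded
size. There is a basis of $H^1(M,\Z)$ in which the Hodge norm is within a
bounded factor of the Euclidean norm of the coordinates; we call it a
{\em bounded basis}. Moreover, for $r<\ell/2$ the $r$-neighbourhoods of
the zeros are disjoint embedded cones, and every point outside them is the
centre of an embedded flat disc of radius $r$.

\begin{lemma}\label{osc}
For every compact $K\subset\cH^1$ and $L>0$ there is $C$ such that
$|P^\eta_v(p)-P^\eta_v(q)|\leq C\|v\|_\eta$ for all $\eta\in K$, all $v$
and all $p,q\in\widetilde M$ at flat distance at most $L$.
\end{lemma}
\begin{proof}
A point of $M$ is either the centre of an embedded flat disc of radius
$\ell/8$, or lies within $\ell/8$ of the apex of an embedded cone of
radius $\ell/3$. The disc and the cone are conformally round discs, on
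which $P_v^\eta$ is harmonic with Dirichlet integral at most
$\|v\|^2_\eta$. The interior gradient estimate bounds the oscillation of
$P^\eta_v$ by $C\|v\|_\eta$ on the concentric disc of radius $\ell/16$,
respectively on the concentric cone of radius $\ell/4$. So this bound
holds on every ball of radius $\ell/16$. It remains to cut a path from $p$
to $q$ into short pieces.
\end{proof}

\subsection{Orbit closures}
An {\em affine invariant submanifold} $\cN\subset\cH^1$ is the image of a
proper immersion of a connected manifold, given locally by real linear
equations in period coordinates together with the area condition. It
carries an ergodic $G$-invariant probability measure of Lebesgue class,
for which the self-intersection set is null. See
\cite[Section~1]{EMM} for details.

\begin{proposition}[see \cite{EM} and Theorems~2.1, 2.2 and
Proposition~2.13 in \cite{EMM}]\label{emm}
Every $G$-orbit closure in $\cH^1$ is an affine invariant submanifold, and
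every closed $G$-invariant set $Z\subset\cH^1$, possibly empty, is a finite
union of such submanifolds. For every such $Z$ there is a function
$u:\cH^1\setminus Z\to[1,\infty)$ with the following properties.
\begin{itemize}
\item[(a)] The closure of each set $\{u\leq L\}$ is a compact subset of
$\cH^1\setminus Z$.
\item[(b)] There is $b>0$ such that for every $c>0$ we have
$\cA_tu\leq cu+b$ for all sufficiently large $t$.
\item[(c)] There is $C_0$ such that $u(B\eta)\leq C_0u(\eta)$ whenever
$\|B\|\leq4$.
\end{itemize}
\end{proposition}
In \cite{EMM} the function $u$ is constructed for a single submanifold.
For a finite union one adds the corresponding functions.

\begin{proposition}[see Theorem~1.5 in \cite{Wr} and Corollary~1.3 in
\cite{Fi}]\label{galois}
Let $\cN$ be an affine invariant submanifold. Project its tangent bundle
to absolute cohomology, and take the sum of all Galois conjugates of the
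projection. The result is a flat subbundle $V$ of the real Hodge bundle
over the immersed manifold. It is defined over $\Q$, it contains the
planes $\cT(\eta)$, and the Kontsevich--Zorich cocycle has no zero
Lyapunov exponent on it.
\end{proposition}

For $\eta\in\cN$ let $V(\eta)$ be the union of the fibres of $V$ over the
finitely many branches of $\cN$ through $\eta$. The set
$\{(\eta,v):v\in V(\eta)\}$ is closed, and $V(B\eta)=V(\eta)$ under our
identification of cohomology groups. Locally, the fibres of $V$ come from
a finite list of rational subspaces. An integer vector outside a given
rational subspace is at a definite distance from it. Hence for every
compact $K\subset\cN$ there is $\vep_K>0$ such that
\begin{equation}\label{inV}
\eta\in K,\quad m\in H^1(M,\Z),\quad\|m^\perp\|_\eta\leq\vep_K
\quad\Longrightarrow\quad m\in V(\eta).
\end{equation}

\section{Bessel inequalities for integer classes}\label{secbessel}
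\begin{definition}
For $m\in H^1(M,\Z)$ and $\eta\in G\omega$ put
\[e^\eta_m=\ex(P^\eta_m),\qquad\rho_m(\eta)=\|m^\perp\|_\eta.\]
The function $e^\eta_m$ descends to $M$, because $m$ has integer periods.
For $f\in L^2(\mu)$ and $\vep>0$ put
\[E_\vep(f,\eta)=\Big(\sum_{0<\rho_m(\eta)\leq\vep}
|\langle f,e^\eta_m\rangle|^2\Big)^{1/2}.\]
\end{definition}
Note that $\rho_m(\eta)=0$ exactly when $m\in\Lambda(\omega)$, and that
these classes give the functions spanning $\Laff(\omega)$.

A family $(u_m)$ in an $L^2$ space has {\em Bessel bound} $b$ if
$\sum_m|\langle f,u_m\rangle|^2\leq b^2\|f\|^2$ for all $f$. The next
lemma is the power series argument of nonharmonic Fourier analysis
(cf.\ \cite{Du-Sc}).

\begin{lemma}\label{perturb}
Let $(u_m)$ have Bessel bound $b$. Let $D$ be a measurable $\R^d$-valued
function with $|D|\leq L$, and let $v_m\in\R^d$ satisfy $|v_m|\leq R$.
Then the families
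\[\big(u_m\,\ex(v_m\cdot D)\big)_m\qquad\text{and}\qquad
\Big(u_m\,\frac{\ex(v_m\cdot D)-1}{|v_m|}\Big)_{v_m\neq0}\]
have Bessel bounds $be^{2\pi dLR}$ and $be^{2\pi dLR}/R$ respectively.
\end{lemma}
\begin{proof}
In multi-index notation,
\[\langle f,u_m\ex(v_m\cdot D)\rangle=\sum_\alpha
\frac{(-2\pi i)^{|\alpha|}}{\alpha!}\,v_m^\alpha\,
\langle fD^\alpha,u_m\rangle.\]
The sequence $(\langle fD^\alpha,u_m\rangle)_m$ has $\ell^2$-norm at most
$bL^{|\alpha|}\|f\|$. Moreover $|v_m^\alpha|\leq R^{|\alpha|}$, and
$|v_m^\alpha|/|v_m|\leq R^{|\alpha|-1}$ if $\alpha\neq0$. Both claims now
follow from the triangle inequality in $\ell^2$.
\end{proof}

\begin{lemma}\label{bessel}
For every compact $K\subset\cH^1$ and $R\geq1$ there is $C$ such that for
all $\eta\in G\omega$ lying in $K$, all $B\in G$ with $\|B\|\leq R$ and all
$f\in L^2(\mu)$,
\begin{gather}
\sum_{\rho_m(\eta)\leq R}|\langle f,e_m^\eta\rangle|^2\leq C\|f\|^2,
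\label{bes1}\\
\sum_{0<\rho_m(\eta)\leq R}
\frac{|\langle f,e_m^{B\eta}-e_m^\eta\rangle|^2}{\rho_m(\eta)^2}
\leq C\|f\|^2.\label{bes2}
\end{gather}
\end{lemma}
\begin{proof}
All bounds in this proof depend only on $K$ and $R$. We identify
$H^1(M,\R)$, with the norm $\|\cdot\|_\eta$, with Euclidean $\R^{2g}$.
Cut $M$ into boundedly many triangles of bounded size, and lift each of
them to $\widetilde M$ within bounded distance of $o$. Let
$p\mapsto\tilde p$ denote the resulting lift.

It suffices to prove \eqref{bes1} for $f$ supported on one triangle. The
map $p\mapsto z(\tilde p)$ identifies this triangle isometrically with a
subset of a square $[-L,L]^2$, with $L$ bounded. Let $\xi_m\in\R^2$ be the
coordinates of $m-m^\perp$ in the basis $[\re\eta],[\im\eta]$. Then
\begin{equation}\label{wave}
e^\eta_m(p)=\ex(\xi_m\cdot z(\tilde p))\,\ex(P^\eta_{m^\perp}(\tilde p)).
\end{equation}
We have $\|m-m'\|_\eta^2\leq|\xi_m-\xi_{m'}|^2+4R^2$ for the classes under
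consideration, and a Hodge ball of bounded radius contains boundedly many
integer classes. So each cell of the lattice $(2L)^{-1}\Z^2$ contains
$\xi_m$ for boundedly many $m$. Split the classes into boundedly many
families, each with at most one $\xi_m$ in every cell. The exponentials
with frequencies in $(2L)^{-1}\Z^2$ are orthogonal on the square.
Lemma~\ref{perturb} with $D=z$ therefore gives a uniform Bessel bound for
the first factors in \eqref{wave}. By Lemma~\ref{osc}, the linear forms
$D(p):v\mapsto P_v^\eta(\tilde p)$ are uniformly bounded. A second
application of Lemma~\ref{perturb}, with $v_m=m^\perp$, proves
\eqref{bes1}.

Now let $D(p)$ be the linear form
$v\mapsto P^{B\eta}_v(\tilde p)-P^\eta_v(\tilde p)$. It vanishes on $\cT$,
so $e^{B\eta}_m=e^\eta_m\,\ex(m^\perp\cdot D)$. It is uniformly bounded by
\eqref{lip} and Lemma~\ref{osc}, since $B\eta$ also ranges over a compact
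set. Thus \eqref{bes2} follows from \eqref{bes1} and Lemma~\ref{perturb}.
\end{proof}

\section{Rigid functions in bounded directions}\label{secrigid}
\begin{proposition}\label{criterion}
Suppose that the vertical direction of $\omega$ is bounded. Let $f$ be a
rigid function of the vertical flow with $\|f\|=1$ and
$f\perp\Laff(\omega)$. Then for every $0<\vep\leq1$,
\[\limsup_{t\to+\infty}E_\vep(f,g_t\omega)\geq\frac1{30}.\]
\end{proposition}
\begin{proof}
We renormalize so that a rigidity time becomes a small fixed number
$\tau$. In the first step we show that $f$ is then locally close to a
$\tau$-periodic function of the vertical coordinate. In the second step we
show that the frequencies of this function give almost integer cohomology
classes. In the third step we compare $f$ with the corresponding functions
$e^\eta_m$.

Let $K$ be the closure of $\{g_t\omega:t\geq0\}$, and let $C_K$ be the
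Bessel bound given by \eqref{bes1} for $R=1$. Choose $\beta>0$ with
\begin{equation}\label{beta}
1-\beta^2-26C_K\beta>26/30.
\end{equation}
Fix $0<\tau<\min(\ell(K),1)/1000$ so small that the total area
$\pi(2g-2+\kappa)(100\tau)^2$ of the cones of radius $100\tau$ is at most
$1/2$, and that $\|f\one_X\|\leq\beta$ for every set $X$ of at most this
measure.

Let $t_k\to+\infty$ be rigidity times of $f$, and put
$\eta=\eta_k=g_{\log(t_k/\tau)}\omega$. Then
$\cF^{\eta,i}_\tau=\cF^{\omega,i}_{t_k}$ and
$\cF^{\eta,1}_s=\cF^{\omega,1}_{s\tau/t_k}$. The horizontal flow of
$\omega$ is strongly continuous on $L^2$, and so
\[\delta_k:=\|f\circ\cF^{\eta,i}_\tau-f\|+
\sup_{|s|\leq10\tau}\|f\circ\cF^{\eta,1}_s-f\|\longrightarrow0.\]
From now on all geometric notions refer to $\eta$. Bounds and implied
constants may depend on $K,\tau,\vep$, but not on $k$.

{\bf Step 1.} Let $M'$ be the set of points at distance at least $100\tau$
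from the zeros. Take a maximal $\tau$-separated subset
$\{p_1,\ldots,p_I\}$ of $M'$; then $I\leq4/(\pi\tau^2)$. Let $Q_j$ be the
embedded square centred at $p_j$ with horizontal and vertical sides of
length $10\tau$. The union $U$ of these squares contains $M'$, so
$\mu(U)\geq1/2$ and $\|f\one_{M\setminus U}\|\leq\beta$. If $p\in Q_j$,
then the disc of radius $\tau/2$ about $p_j$ lies in the flat disc of
radius $9\tau$ about $p$. These small discs are disjoint, so $p$ belongs
to at most $324$ squares. After renumbering we may therefore assume that
\begin{equation}\label{root}
\frac1{\mu(Q_1)}\int_{Q_1}|f|^2\,d\mu\leq\frac{324}{I\mu(Q_1)}
\leq648<26^2.
\end{equation}

Join $p_j$ to $p_l$ by a segment whenever their distance is at most
$3\tau$. Any path in $M'$ can be cut into pieces of length at most $\tau$,
and the division points can be moved to nearby points $p_j$. This deforms
it into a path in our graph. Since $M'$ is the complement of disjoint
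discs, the graph is connected and its cycles generate $H_1(M,\Z)$. Choose
a spanning tree and lift it to $\widetilde M$ within bounded distance of
$o$. This determines a lift of each $Q_j$. Let $y_j:Q_j\to\R$ be the value
of $P^\eta_{v_0}$ on this lift, where $v_0=[\im\eta]$. Each edge $jl$,
closed up through the tree and suitably oriented, gives a class
$\gamma_{jl}\in H_1(M,\Z)$ such that
\begin{equation}\label{transition}
y_j=y_l+v_0(\gamma_{jl})
\end{equation}
on the square of side $\tau$ centred at $p_j$. That square lies in
$Q_j\cap Q_l$. The classes $\gamma_{jl}$ are represented by loops of
bounded length, they generate $H_1(M,\Z)$, and they vanish for the edges
of the tree.

For $y\in\R/\tau\Z$ let $F_j(y)$ be the mean of $f$ over the ten
horizontal segments of $Q_j$ on which $y_j\equiv y$. For almost every
$p\in Q_j$, the Cauchy--Schwarz inequality gives
\[|f(p)-F_j(y_j(p))|^2\leq\frac1{100\tau}\sum_{|n|\leq10}
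\int_{-10\tau}^{10\tau}
|f(p)-f(\cF^{\eta,1}_s\cF^{\eta,i}_{n\tau}p)|^2\,ds.\]
Both flows preserve $\mu$, so integration yields
\begin{equation}\label{local}
\|f-F_j\circ y_j\|_{L^2(Q_j)}=O(\delta_k).
\end{equation}

{\bf Step 2.} We give $\R/\tau\Z$ its Haar probability measure. By
\eqref{transition} and \eqref{local}, for every edge we have
$\|F_j(\,\cdot+v_0(\gamma_{jl}))-F_l\|=O(\delta_k)$. Put $F=F_1$. Using
first the edges of the tree and then the remaining edges, we obtain
\begin{equation}\label{oneF}
\|F_j-F\|=O(\delta_k),\qquad
\|F(\,\cdot+v_0(\gamma_{jl}))-F\|=O(\delta_k).
\end{equation}
Write $F(y)=\sum_{\xi\in\tau^{-1}\Z}c_\xi\ex(\xi y)$. By \eqref{root},
$\sum|c_\xi|^2\leq26^2$.

We claim that for all $v\in H^1(M,\R)$,
\begin{equation}\label{lattice}
\min_{m\in H^1(M,\Z)}\|v-m\|_\eta
=O\Big(\sum_{jl}|\ex(v(\gamma_{jl}))-1|\Big).
\end{equation}
Indeed, take the basis of $H_1(M,\Z)$ dual to a bounded basis. By
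Lemma~\ref{osc}, the $\gamma_{jl}$ have bounded coordinates in it. A
bounded subset of $\Z^{2g}$ has only finitely many subsets. Hence each
basis vector is a sum of boundedly many classes $\pm\gamma_{jl}$, and
\eqref{lattice} follows by rounding the coordinates of $v$.

Let $m_\xi$ be an integer class nearest to $\xi v_0$, and put
$w_\xi=\xi v_0-m_\xi$. Parseval's identity, \eqref{oneF} and
\eqref{lattice} give
\begin{equation}\label{freq}
\sum_\xi|c_\xi|^2\|w_\xi\|_\eta^2=O(\delta_k^2).
\end{equation}
Let $\Xi=\{\xi:\|w_\xi\|_\eta\leq\vep\}$. Then
$\sum_{\xi\notin\Xi}|c_\xi|^2=O(\delta_k^2)$. For $\xi\in\Xi$ we have
$\rho_{m_\xi}(\eta)=\|w_\xi^\perp\|_\eta\leq\vep$. Moreover, the classes
$m_\xi$, $\xi\in\Xi$, are distinct, because $\|v_0\|_\eta=1$ and
$1/\tau>2\vep$.

{\bf Step 3.} For $p\in U$ let $\tilde p$ be the lift of $p$ to the first
square $Q_j$ containing it, and let $D(p)$ be the linear form
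$v\mapsto P^\eta_v(\tilde p)$. Put $D=0$ outside $U$. By Lemma~\ref{osc},
$D$ is bounded. On $U$ we have
$\ex(\xi P^\eta_{v_0}(\tilde p))=e^\eta_{m_\xi}(p)\,\ex(w_\xi\cdot D(p))$.
It follows from \eqref{local}, \eqref{oneF} and \eqref{freq} that
\[\Big\|f-\sum_{\xi\in\Xi}c_\xi\,e^\eta_{m_\xi}\ex(w_\xi\cdot D)
\Big\|_{L^2(U)}=O(\delta_k).\]
Taking the inner product with $f\one_U$, we get
\[\|f\one_U\|^2=\sum_{\xi\in\Xi}\bar c_\xi
\langle f\one_U,e^\eta_{m_\xi}\rangle
+\sum_{\xi\in\Xi}\bar c_\xi\big\langle f\one_U,
e^\eta_{m_\xi}(\ex(w_\xi\cdot D)-1)\big\rangle+O(\delta_k).\]
By the Cauchy--Schwarz inequality, \eqref{bes1}, Lemma~\ref{perturb} and
\eqref{freq}, the second sum is $O(\delta_k)$. In the first sum write
$f\one_U=f-f\one_{M\setminus U}$, and recall that
$\langle f,e^\eta_m\rangle=0$ when $\rho_m(\eta)=0$. This gives
\[1-\beta^2\leq26\big(E_\vep(f,\eta_k)+C_K\beta\big)+O(\delta_k).\]
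Letting $k\to\infty$ and using \eqref{beta} completes the proof.
\end{proof}

\section{Growth of the Hodge norm on Teichm\"uller discs}\label{secgrowth}
For $v\neq0$ put $\psi_v(\eta)=\|v\|_\eta^{-1}$, viewed as a function on a
$G$-orbit. The following lemma is a form of Forni's subharmonicity
estimates \cite{Fo}. We include a short proof.

\begin{lemma}\label{super}
The function $t\mapsto\cA_t\psi_v(\eta)$ is nonincreasing for $t\geq0$, and
\[\cA_t(\psi_v^2)\leq\psi_v^2,\qquad
\cA_{t+t'}\psi_v\leq\cA_t\cA_{t'}\psi_v\qquad\text{for }t,t'\geq0.\]
If $\psi_v$ is not constant on $G\eta$, then
$\cA_t\psi_v(\eta)<\psi_v(\eta)$ for some $t$.
\end{lemma}
\begin{proof}
The complex structures on $G\eta$ are those with Beltrami coefficients
$\zeta\bar\eta/\eta$, $|\zeta|<1$, and $\cA_t$ at $\eta$ is the mean over
the circle $|\zeta|=\tanh t$. Choose a symplectic basis $(a_j,b_j)$ of
$H_1(M,\R)$ such that $v(b_1)=1$ and $v$ vanishes on the other basis
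vectors. The period matrix in this basis is holomorphic in $\zeta$
\cite{Ah}. So its imaginary part $Y(\zeta)$ is harmonic, and it is
positive definite. Let $\alpha_1,\ldots,\alpha_g$ be the holomorphic forms
dual to the $a_j$. The harmonic representative of $v$ is
$\im\sum x_j\alpha_j$, where $x$ is the first column of $Y^{-1}$. By the
bilinear relations, $\|v\|^2=(Y^{-1})_{11}$. Therefore
\[\psi_v^2=\min\{x^{\top}Y(\zeta)x:\ x\in\R^g,\ x_1=1\}.\]
A continuous infimum of harmonic functions is superharmonic. Hence
$\psi_v^2$ is superharmonic, and so is its square root. This gives the
monotonicity and the first inequality. Since
$g_{t'}r_\varphi g_t\in SO(2)g_sSO(2)$ with $0\leq s\leq t+t'$, the
operator $\cA_t\cA_{t'}$ acts on $\psi_v$ as an average of such $\cA_s$.
This gives the second inequality.

Finally, suppose that $\cA_t\psi_v(\eta)=\psi_v(\eta)$ for all $t$. Then
$\cA_t\big((\psi_v-\psi_v(\eta))^2\big)(\eta)\leq0$ for all $t$, so
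$\psi_v$ is constant.
\end{proof}

Let $\cN$ be the orbit closure of $\omega$. Let $Z$ be the set of
$\eta\in\cN$ for which some nonzero $v\in V(\eta)$ has constant Hodge norm
on $G\eta$. This set is $G$-invariant, and it is closed because the unit
sphere is compact. By Proposition~\ref{galois} it has measure zero in
$\cN$, since such a vector has Lyapunov exponent zero. As $G\omega$ is
dense in $\cN$, it follows that $\omega\notin Z$. From now on $u$ is the
function attached to this set $Z$ by Proposition~\ref{emm}.

\begin{lemma}\label{growth}
For every compact $K\subset\cN\setminus Z$ and $q>0$ there is $t_0$ such
that $\cA_t\psi_v(\eta)\leq q\,\psi_v(\eta)$ for all $t\geq t_0$,
$\eta\in K$ and $v\in V(\eta)\setminus\{0\}$.
\end{lemma}
\begin{proof}
The pairs $(\eta,v)$ with $\eta\in K$, $v\in V(\eta)$ and $\|v\|_\eta=1$
form a compact set. On it $\cA_t\psi_v(\eta)$ is continuous in $(\eta,v)$
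and nonincreasing in $t$. By Dini's theorem it suffices to show that
$a=\lim_{t\to\infty}\cA_t\psi_v(\eta)$ vanishes for each such pair.

Fix $\delta>0$, and let $K_0$ be the intersection of $\cN$ with the
closure of $\{u\leq2b/\delta^2\}$. This is a compact subset of
$\cN\setminus Z$. By the last assertion of Lemma~\ref{super},
monotonicity and compactness, there are $t_1$ and $c>0$ such that
$\cA_{t_1}\psi_w(\eta')\leq(1-c)\psi_w(\eta')$ for all $\eta'\in K_0$ and
all nonzero $w\in V(\eta')$. Let $\chi$ be the indicator of the complement
of $K_0$. On the whole orbit $G\eta$ we then have
\[\cA_{t_1}\psi_v\leq(1-c)\psi_v+c\chi\psi_v.\]
For large $t$ we have $\cA_tu(\eta)\leq2b$, and so
$\cA_t\chi(\eta)\leq\delta^2$. The Cauchy--Schwarz inequality and
$\cA_t(\psi_v^2)(\eta)\leq1$ give $\cA_t(\chi\psi_v)(\eta)\leq\delta$.
Consequently,
\[\cA_{t+t_1}\psi_v(\eta)\leq\cA_t\cA_{t_1}\psi_v(\eta)
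\leq(1-c)\cA_t\psi_v(\eta)+c\delta.\]
Letting $t\to\infty$ gives $a\leq\delta$, and $\delta$ was arbitrary.
\end{proof}

\section{Mild mixing of direction flows}\label{secmain}
\begin{lemma}\label{cantor}
For every sufficiently large integer $N$ there is a set $S_N\subset[0,1]$
of Hausdorff dimension at least $\log(N/2)/\log N$ with the following
property. For every $s\in S_N$ the ray $\{g_th_s\omega:t\geq0\}$ is
relatively compact, and
\[\lim_{\vep\to0}\ \sup_{t\geq0}E_\vep(f,g_th_s\omega)=0
\qquad\text{for all }f\in L^2(\mu).\]
\end{lemma}
\begin{proof}
In the first step we replace circle averages by averages over $N$ points
of a horocycle. In the second step we define a height function $\Psi$ that
these averages contract. In the third step we construct $S_N$ by keeping
$u$ and $\Psi$ bounded. In the last step we deduce the estimate for
$E_\vep$.

{\bf Step 1.} Put $t_*=\frac12\log N$, $R=2\sqrt N$ and
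$B_j=g_{t_*}h_{j/N}$ for $0\leq j<N$. Then $\|B_j\|\leq R$. If
$0\leq\varphi\leq\pi/4$ and $j/N\leq\tan\varphi\leq(j+1)/N$, then
\[g_{t_*}r_\varphi B_j^{-1}=
\begin{pmatrix}\cos\varphi&0\\-N^{-1}\sin\varphi&1/\cos\varphi
\end{pmatrix}h_{N\tan\varphi-j}\]
has norm at most $4$. These $\varphi$ fill an interval of length at least
$1/(2N)$. So if $F\geq0$ satisfies $F(B\eta)\leq C_0F(\eta)$ for
$\|B\|\leq4$, then
\begin{equation}\label{horo}
\frac1N\sum_{j=0}^{N-1}F(B_j\eta)\leq4\pi C_0\,\cA_{t_*}F(\eta).
\end{equation}
Apply this to $u$. By Proposition~\ref{emm} there is $b_1$, independent of
$N$, such that for all large $N$,
\begin{equation}\label{driftu}
\frac1N\sum_ju(B_j\eta)\leq\frac18u(\eta)+b_1
\qquad\text{for }\eta\in G\omega.
\end{equation}
Put $L_1=\max(8b_1,u(\omega))$, and let $K$ be the intersection of $\cN$
with the closure of $\{u\leq L_1\}$. This compact subset of
$\cN\setminus Z$ contains $\omega$ and does not depend on $N$. Let
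\[\cL=\{m\in H^1(M,\Z)\cap V(\omega):m^\perp\neq0\}.\]
For $m\in\cL$ we have $m^\perp\in V(\omega)$, since each subspace making
up $V(\omega)$ contains $\cT$. By \eqref{lip}, \eqref{horo} and
Lemma~\ref{growth}, for all large $N$,
\begin{equation}\label{driftm}
\frac1N\sum_j\frac1{\rho_m(B_j\eta)}\leq\frac1{64\,\rho_m(\eta)}
\qquad\text{for }m\in\cL\text{ and }\eta\in G\omega\text{ lying in }K.
\end{equation}
Fix such an $N$. The constants below may depend on it.

{\bf Step 2.} Choose an orthonormal basis $(f_n)_{n\geq1}$ of $L^2(\mu)$,
and define a weaker norm by
$|f|_*^2=\sum_n2^{-n}|\langle f_n,f\rangle|^2$. Summing \eqref{bes1} and
\eqref{bes2} over the basis, we get
\begin{equation}\label{besstar}
\sum_{\rho_m(\eta)\leq R}|e^\eta_m|_*^2\leq C,\qquad
\sum_{0<\rho_m(\eta)\leq R}
\frac{|e_m^{B\eta}-e_m^\eta|_*^2}{\rho_m(\eta)^2}\leq C
\end{equation}
for $\eta\in K$ and $\|B\|\leq R$. Put $d_m=e^\omega_m$ if
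$\rho_m(\omega)\leq1$, and $d_m=0$ otherwise. Then
$\sum_m|d_m|_*^2\leq C$. Choose numbers $a_m>0$, $m\in\cL$, with
$\sum a_m/\rho_m(\omega)\leq1$. For $\eta\in G\omega$ define
\[W_m(\eta)=a_m+\one_{\{\rho_m(\eta)\leq1\}}\,|e^\eta_m-d_m|_*^2,\qquad
\Psi(\eta)=\Big(\sum_{m\in\cL}\frac{W_m(\eta)}{\rho_m(\eta)}\Big)^{1/2}.\]
The terms $d_m$ are subtracted to ensure that $\Psi(\omega)\leq1$, however
closely $\cT$ is approximated by integer classes.

Let $\eta\in K$ and $\|B\|\leq R$. By \eqref{lip}, $\rho_m(B\eta)\leq1$
implies $\rho_m(\eta)\leq R$. Hence
$W_m(B\eta)^{1/2}\leq W_m(\eta)^{1/2}+x_m$, where
\[x_m=\one_{\{\rho_m(\eta)\leq R\}}\,|e^{B\eta}_m-e^\eta_m|_*
+\one_{\{1<\rho_m(\eta)\leq R\}}\big(|e^\eta_m|_*+|d_m|_*\big).\]
We have $1/\rho_m(B\eta)\leq R/\rho_m(\eta)$, and
$1/\rho\leq R/\rho^2$ for $0<\rho\leq R$. So \eqref{besstar} shows that
$\sum_{m\in\cL}x_m^2/\rho_m(B\eta)\leq C_1^2$, with $C_1$ independent of
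$\eta$ and $B$. By Minkowski's inequality,
\[\Psi(B\eta)\leq
\Big(\sum_{m\in\cL}\frac{W_m(\eta)}{\rho_m(B\eta)}\Big)^{1/2}+C_1.\]
Average this over $B=B_j$. The concavity of the square root and
\eqref{driftm} give
\begin{equation}\label{driftpsi}
\frac1N\sum_j\Psi(B_j\eta)\leq\frac18\Psi(\eta)+C_1
\qquad\text{for }\eta\in G\omega\text{ lying in }K.
\end{equation}

{\bf Step 3.} Put $L_2=\max(8C_1,1)$. Call $\eta\in G\omega$ {\em good} if
$u(\eta)\leq L_1$ and $\Psi(\eta)\leq L_2$. Then $\omega$ is good, and all
good points lie in $K$. If $\eta$ is good, the averages in \eqref{driftu}
and \eqref{driftpsi} are at most $L_1/4$ and $L_2/4$ respectively. By
Markov's inequality, $B_j\eta$ is good for at least $N/2$ digits $j$. For
each good $\eta$ select $\lceil N/2\rceil$ such digits.

Let $S_N$ be the set of sums $s=\sum_{n\geq1}j_nN^{-n}$, where
$\omega_0=\omega$, the digit $j_n$ is one of those selected for
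$\omega_{n-1}$, and $\omega_n=B_{j_n}\omega_{n-1}$. Choosing the digits
uniformly at random defines a probability measure on $S_N$. It gives mass
at most $3(N/2)^{-n}$ to every interval of length $N^{-n}$. By the mass
distribution principle, $\dim_HS_N\geq\log(N/2)/\log N$.

Fix $s\in S_N$, and let $s_n=\sum_{l\leq n}j_lN^{-l}$. The relation
$g_th_x=h_{e^{2t}x}g_t$ gives $\omega_n=g_{nt_*}h_{s_n}\omega$ by
induction. Therefore, for $t=nt_*+t'$ with $0\leq t'<t_*$,
\begin{equation}\label{shadow}
g_th_s\omega=B\omega_n,\qquad\text{where }
B=g_{t'}h_{N^n(s-s_n)}\text{ satisfies }\|B\|\leq R.
\end{equation}
In particular, the ray is relatively compact.

{\bf Step 4.} Let $\eta$ be good and $\vep\leq\min(1,\vep_K)$. If
$0<\rho_m(\eta)\leq\vep$, then $m\in\cL$ by \eqref{inV}, and
$a_m\leq L_2^2\vep$ because $\Psi(\eta)\leq L_2$. Consequently,
\[\Big(\sum_{0<\rho_m(\eta)\leq\vep}|e^\eta_m|_*^2\Big)^{1/2}\leq
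L_2\sqrt\vep+\Big(\sum_{m\in\cL,\ a_m\leq L_2^2\vep}|d_m|_*^2\Big)^{1/2}.\]
The right-hand side does not depend on $\eta$. It tends to zero with
$\vep$, since all $a_m$ are positive and $\sum|d_m|_*^2<\infty$. Thus
\begin{equation}\label{tight}
\lim_{\vep\to0}\ \sup_{\eta\text{ good}}E_\vep(f,\eta)=0
\end{equation}
for $f=f_n$, $n\geq1$. By \eqref{bes1}, the seminorms
$E_\vep(\,\cdot\,,\eta)$ with $\vep\leq1$ and $\eta\in K$ are uniformly
bounded on $L^2(\mu)$. So \eqref{tight} holds for all $f$. Finally,
\eqref{shadow}, \eqref{lip} and \eqref{bes2} show that for $R\vep\leq1$,
\[E_\vep(f,g_th_s\omega)\leq E_{R\vep}(f,\omega_n)+C\vep\|f\|.\]
Since every $\omega_n$ is good, the lemma follows.
\end{proof}

\begin{theorem}\label{main}
Let $(M,\omega)$ be any Abelian differential of genus $g\geq2$. Let
$\mathcal{D}\subset S^1$ be the set of bounded directions $\theta$ such
that every rigid function of $\cF^{\omega,\theta}$ belongs to
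$\Laff(\omega)$. Then $\dim_H(\mathcal{D}\cap J)=1$ for every nonempty
open arc $J\subset S^1$.
\end{theorem}
\begin{proof}
The space $\Laff(\omega)$ does not change along $G\omega$, and $G$ acts on
directions by diffeomorphisms. After replacing $\omega$ by a suitable
$B\omega$, we may assume that $J$ contains the directions of all vectors
$i-s$ with $s\in[0,1]$. The flow $\cF^{\omega,i-s}$ is the vertical flow
of $h_s\omega$.

Let $s\in S_N$, and let $f$ be rigid for this flow. The orthogonal
projection onto $\Laff(\omega)$ commutes with the flow. So the component
$f'$ of $f$ orthogonal to $\Laff(\omega)$ is rigid too. If $f'\neq0$, then
Proposition~\ref{criterion}, applied to $h_s\omega$ and $f'/\|f'\|$,
contradicts Lemma~\ref{cantor}. Hence the direction of $i-s$ belongs to
$\mathcal{D}$. It follows that
$\dim_H(\mathcal{D}\cap J)\geq\log(N/2)/\log N$ for all large $N$.
\end{proof}

\begin{corollary}\label{equiv}
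For an Abelian differential $(M,\omega)$ the following are equivalent:
\begin{itemize}
\item[(i)] $\Lambda(\omega)=\{0\}$;
\item[(ii)] the mildly mixing directions have Hausdorff dimension one in
every nonempty open arc;
\item[(iii)] some direction flow is mildly mixing;
\item[(iv)] some direction flow is weakly mixing.
\end{itemize}
\end{corollary}
\begin{proof}
Theorem~\ref{main} shows that (i) implies (ii). Clearly (ii) implies
(iii), and (iii) implies (iv). A nonzero $m\in\Lambda(\omega)$ gives a
nonconstant eigenfunction in every direction, so (iv) implies (i).
\end{proof}

The billiard flow in a rational polygon, restricted to an invariant
surface, is a direction flow of the unfolded differential. By
Corollary~1.2 in \cite{ACF}, condition (iv) holds for the unfolding apart
from two families of polygons. The first consists of the almost integrable
polygons. These are drawn on the grid obtained by reflecting a rectangle,
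or a triangle with angles $(\pi/2,\pi/4,\pi/4)$, $(\pi/3,\pi/3,\pi/3)$ or
$(\pi/2,\pi/3,\pi/6)$. The second consists of the polygons whose sides are
parallel to two perpendicular axes, with the sides parallel to one of the
axes all commensurable.

\begin{corollary}\label{billiards}
For every rational polygon outside these two families, the directions in
which the billiard flow is mildly mixing have Hausdorff dimension one in
every nonempty open arc.
\end{corollary}

To pass to families of surfaces we use the following consequence of the
slicing inequality \cite[2.10.25]{Fed}.

\begin{proposition}\label{slice}
Let $X\subset\R^{n-1}\times\R$. If $\dim_H\{s:(x,s)\in X\}=1$ for all $x$
in a set of positive Lebesgue measure, then $\dim_HX=n$.
\end{proposition}

\begin{corollary}\label{strata}
If $g\geq2$, then in every nonempty open subset of every stratum $\cH$ the
differentials with mildly mixing vertical flow form a set of Hausdorff
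dimension $\dim_\R\cH=2(2g+\kappa-1)$. The analogous statement holds in
every affine invariant submanifold that contains at least one differential
with a weakly mixing direction.
\end{corollary}
\begin{proof}
Pass to the universal cover of a component of the stratum, or of the
immersed submanifold. For a nonzero integer class $m$, the condition
$m\in\cT(\omega)$ is the real analytic equation
$m\wedge[\re\omega]\wedge[\im\omega]=0$ in $\bigwedge^3H^1(M,\R)$. It does
not hold identically. For a stratum this is because the absolute periods
fill an open set and $2g>2$. For a submanifold it follows from the
hypothesis. Hence $\Lambda(\omega)=\{0\}$ almost everywhere. In period
coordinates, take a small flow box for the rotation flow
$\omega\mapsto e^{is}\omega$ inside the given open set.
Corollary~\ref{equiv} applies to almost every orbit segment of this box,
and Proposition~\ref{slice} completes the proof.
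\end{proof}

\section{Mild mixing of interval exchange transformations}
Let $\pi$ be an irreducible permutation of $\{1,\ldots,d\}$, and let
$\Delta$ be the open simplex of positive vectors $\lambda\in\R^d$ with
$\sum\lambda_j=1$. Cut $[0,1)$ into consecutive intervals $I_j$ of lengths
$\lambda_j$. The map $T_\lambda$ translates each $I_j$ so that it becomes
the $\pi(j)$-th interval from the left. We call $\pi$ a {\em rotation} if
$\pi(j+1)\equiv\pi(j)+1\pmod d$ for all $j<d$. In that case $T_\lambda$ is
a circle rotation, and it is never mildly mixing.

\begin{definition}
Veech's permutation $\sigma$ of $\{0,\ldots,d\}$ is given by
$\sigma(0)=\pi^{-1}(1)-1$, $\sigma(\pi^{-1}(d))=d$, and
$\sigma(j)=\pi^{-1}(\pi(j)+1)-1$ otherwise. The permutation $\pi$ is of
{\em type W} if $0$ and $d$ lie in different cycles of $\sigma$.
\end{definition}

\begin{lemma}\label{suspension}
Suppose that $\pi$ is not of type W. There is a nonzero $\nu\in\R^d$ with
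$\sum\nu_j=0$ that has the following property. For every
$\lambda\in\Delta$ with $T_\lambda$ ergodic there are a differential
$(M,\omega)$ and a map $y:M\to\R/\Z$ with $dy=\im\omega$ such that, for
$0\leq s<\min_j\lambda_j$, the flow $\cF^{\omega,i-s}$ is the special flow
over $T_{\lambda+s\nu}$ with roof $1$ and height coordinate $y$.
\end{lemma}
\begin{proof}
Let $n\geq1$ be minimal with $\sigma^n(d)=0$, and put
$X=\{d,\sigma(d),\ldots,\sigma^{n-1}(d)\}$. For $1\leq j\leq d$ let
$\varrho(j)=\sigma(j)+1$ if $j\in X$, and $\varrho(j)=j+1$ otherwise.
Since $\sigma(X)=(X\setminus\{d\})\cup\{0\}$, the map $\varrho$ permutes
$\{1,\ldots,d\}$. For $j\in X$ we have $j\neq0$ and $\sigma(j)\neq d$, so
$T_\lambda I_{\varrho(j)}$ is the right neighbour of $T_\lambda I_j$.

Take the rectangles $\overline{I_j}\times[0,1]$. Glue the top of the
$j$-th one to $T_\lambda I_j\times\{0\}$, and glue its right side to the
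left side of the $\varrho(j)$-th one. We obtain a compact translation
surface, on which the second coordinate $y$ is well defined modulo $1$.
Its vertical flow is the special flow over $T_\lambda$ with roof $1$. The
surface is connected because $T_\lambda$ is ergodic.

Let $T'$ be the time one map of $\cF^{\omega,i-s}$ on the level $y=0$.
Write $T_\lambda x=x+w_j$ on $I_j$, and let $J_j$ be the initial
subinterval of $I_j$ of length $s$. On $I_j\setminus J_j$ we have
$T'x=x+w_j-s$. Orbits starting in $J_{\varrho(j)}$ cross into the $j$-th
rectangle, so $T'$ translates $J_{\varrho(j)}$ onto the final subinterval
of $T_\lambda I_j$ of length $s$. This translation is by $w_j-s$ if
$j\notin X$, and by $w_{\varrho(j)}-s$ if $j\in X$. Let $I_j'$ be obtained
from $I_j$ by adding $J_{j+1}$ if $j\notin X$, and by removing $J_j$ if
$j\notin\varrho(X)$. These are consecutive intervals, and $T'x=x+w_j-s$ on
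$I_j'$. The image of $I_j'$ meets $T_\lambda I_j$ in a set containing its
left endpoint, so the images are again ordered by $\pi$. Hence
$T'=T_{\lambda+s\nu}$, where
\[\nu_j=\one_{\{j\notin X\}}-\one_{\{j\notin\varrho(X)\}}.\]
Clearly $\sum\nu_j=0$. Finally $\nu\neq0$, because $T'$ depends on $s$.
\end{proof}

\begin{theorem}\label{iet}
Let $\pi$ be an irreducible permutation that is not a rotation. In every
nonempty open subset of $\Delta$, the set of $\lambda$ for which
$T_\lambda$ is mildly mixing has Hausdorff dimension $d-1$.
\end{theorem}
\begin{proof}
For type W this is due to Robertson \cite{Ro}. He shows that linearly
recurrent exchanges of type W are mildly mixing and, using \cite{CCM},
that the linearly recurrent parameters form a winning set. Such a set has
full dimension in every open set.

Suppose that $\pi$ is not of type W. By Theorem~A in \cite{Av-Fo},
$T_\lambda$ is weakly mixing for almost every $\lambda$. Fix such a
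$\lambda$, and take $(M,\omega)$ from Lemma~\ref{suspension}. Every
eigenfunction of the vertical flow is then a function of $y$. It follows
that $M$ has genus at least two, since linear flows on a torus have
discrete spectrum. It also follows that $\Laff(\omega)$ consists of
functions of $y$.

Fix $0<\delta<\min_j\lambda_j$. By Theorem~\ref{main}, there is a set of
$s\in(0,\delta)$ of Hausdorff dimension one for which every rigid function
of $\cF^{\omega,i-s}$ depends only on $y$. Take such an $s$. A rigid
function of $T_{\lambda+s\nu}$ extends to a rigid function of the special
flow that does not depend on the height. So it is constant, and
$T_{\lambda+s\nu}$ is mildly mixing. Since $\delta$ is arbitrarily small,
almost every line parallel to $\nu$ that meets the given open set contains
a one-dimensional set of mildly mixing parameters inside it. The theorem
now follows from Proposition~\ref{slice}.
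\end{proof}

\begin{thebibliography}{99}
\bibitem{Ah} L.~V. Ahlfors, \emph{The complex analytic structure of the
space of closed Riemann surfaces}, in: Analytic Functions, Princeton Univ.
Press, 1960, 45--66.

\bibitem{ACF} F. Arana-Herrera, J. Chaika, G. Forni, \emph{Weak mixing in
rational billiards}, arXiv:2410.11117.

\bibitem{Av-De} A. Avila, V. Delecroix, \emph{Weak mixing directions in
non-arithmetic Veech surfaces}, J. Amer. Math. Soc. 29 (2016), 1167--1208.

\bibitem{Av-Fo} A. Avila, G. Forni, \emph{Weak mixing for interval
exchange transformations and translation flows}, Ann. of Math. (2) 165
(2007), 637--664.

\bibitem{CCM} J. Chaika, Y. Cheung, H. Masur, \emph{Winning games for
bounded geodesics in moduli spaces of quadratic differentials}, J. Mod.
Dyn. 7 (2013), 395--427.

\bibitem{Du-Sc} R.~J. Duffin, A.~C. Schaeffer, \emph{A class of
nonharmonic Fourier series}, Trans. Amer. Math. Soc. 72 (1952), 341--366.

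\bibitem{EM} A. Eskin, M. Mirzakhani, \emph{Invariant and stationary
measures for the $SL(2,\R)$ action on moduli space}, Publ. Math. Inst.
Hautes \'Etudes Sci. 127 (2018), 95--324.

\bibitem{EMM} A. Eskin, M. Mirzakhani, A. Mohammadi, \emph{Isolation,
equidistribution, and orbit closures for the $SL(2,\R)$ action on moduli
space}, Ann. of Math. (2) 182 (2015), 673--721.

\bibitem{Fed} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{Fe-Hu} S. Ferenczi, P. Hubert, \emph{Rigidity of square-tiled
interval exchange transformations}, J. Mod. Dyn. 14 (2019), 153--177.

\bibitem{Fi} S. Filip, \emph{Zero Lyapunov exponents and monodromy of the
Kontsevich--Zorich cocycle}, Duke Math. J. 166 (2017), 657--706;
arXiv:1410.2129.

\bibitem{Fo} G. Forni, \emph{Deviation of ergodic averages for
area-preserving flows on surfaces of higher genus}, Ann. of Math. (2) 155
(2002), 1--103.

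\bibitem{Fo2} G. Forni, \emph{Effective unique ergodicity and weak mixing
of translation flows}, arXiv:2311.02714.

\bibitem{Fr} K. Fr\k{a}czek, \emph{Density of mild mixing property for
vertical flows of Abelian differentials}, Proc. Amer. Math. Soc. 137
(2009); arXiv:0903.3331.

\bibitem{Fr-Le-Le} K. Fr\k{a}czek, M. Lema\'nczyk, E. Lesigne, \emph{Mild
mixing property for special flows under piecewise constant functions},
Discrete Contin. Dyn. Syst. 19 (2007), 691--710.

\bibitem{Fu-We} H. Furstenberg, B. Weiss, \emph{The finite multipliers of
infinite ergodic transformations}, Lecture Notes in Math. 668, Springer,
1978, 127--132.

\bibitem{Ka} A. Katok, \emph{Interval exchange transformations and some
special flows are not mixing}, Israel J. Math. 35 (1980), 301--310.

\bibitem{Kl-We} D. Kleinbock, B. Weiss, \emph{Bounded geodesics in moduli
space}, Int. Math. Res. Not. 2004, no.~30, 1551--1560.

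\bibitem{Ro} D. Robertson, \emph{Mild mixing of certain interval-exchange
transformations}, Ergodic Theory Dynam. Systems 39 (2019);
arXiv:1609.06003.

\bibitem{Ve} W.~A. Veech, \emph{The metric theory of interval exchange
transformations I. Generic spectral properties}, Amer. J. Math. 106
(1984), 1331--1359.

\bibitem{Wr} A. Wright, \emph{The field of definition of affine invariant
submanifolds of the moduli space of abelian differentials}, Geom. Topol.
18 (2014), 1323--1341.
\end{thebibliography}

\end{document}
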